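\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\Lin}{\mathcal{L}}
\newcommand{\Cay}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cj}{\overline}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ker}{Ker}

\begin{document}

\title[Traveling Waves on the Heisenberg Group]
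{Traveling Waves for the Schr\"odinger and Szeg\H{o} Equations on the Heisenberg Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the focusing energy-critical Schr\"odinger equation on the Heisenberg
group $\Hb^n$, which is cubic when $n=1$. For every speed $|\beta|<n$, and with no
symmetry assumption, we find all its ground state traveling waves in closed form.
They are orbitally stable if $|\beta|>n/\sqrt{2n+1}$ and unstable if
$|\beta|<n/\sqrt{2n+1}$. For the resonant limit, the cubic Szeg\H{o} equation on $\Hb^1$,
we classify all radial traveling waves: they are the square roots of derivatives of finite
Blaschke products. The first result rests on a sharp Hardy--Littlewood--Sobolev
inequality with a complex kernel. It contains the inequality of Frank and Lieb,
and it leads to the Lieb--Solovej inequality on the complex ball.
\end{abstract}

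\maketitle

\section{Introduction}

The Schr\"odinger flow on the Heisenberg group has no global dispersion, as
Bahouri, G\'erard, and Xu \cite{BGX} discovered. To understand nonlinear waves in this
situation, G\'erard and Grellier \cite{GG} proposed a one-dimensional model,
the cubic Szeg\H{o} equation. On the real line, Pocovnicu \cite{Po} proved that its
traveling waves are the functions $C/(x-p)$, $\Im p<0$, and that they are orbitally stable.
The model is completely integrable, and its long-time dynamics has since been
studied in depth; see \cite{GG26} and the references there.
In this paper we address the same two questions, classification and stability,
on the Heisenberg group itself, where no Lax pair is available.

Let $\Hb^n=\C^n\times\R$, with the product
$(z,s)(z',s')=(z+z',s+s'+2\Im z\cdot\bar z')$ and the Lebesgue measure. We set
\[
Z_j=\partial_{z_j}+i\bar z_j\partial_s,\qquad
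L=-\frac12\sum_{j=1}^n(Z_j\bar Z_j+\bar Z_jZ_j),\qquad D=-i\partial_s,
\]
and $(f,g)=\Re\int f\bar g$. The energy space $\dot H^1$ is the completion of $C_c^\infty(\Hb^n)$
for the norm $\|u\|=(Lu,u)^{1/2}$. It embeds in $L^q$ for $q=2+2/n$ \cite{FS}. Since
\begin{equation}\label{Kohn}
L-nD=-\sum_jZ_j\bar Z_j\geq0,\qquad L+nD=-\sum_j\bar Z_jZ_j\geq 0,
\end{equation}
the form $((L-\beta D)u,u)$ is equivalent to $\|u\|^2$ when $|\beta|<n$.
We study \emph{the focusing energy-critical Schr\"odinger equation}
\begin{equation}\label{NLS}
i\partial_tu=Lu-|u|^{2/n}u .
\end{equation}
Its energy and momentum are
\[
E(u)=\frac12(Lu,u)-\frac1q\int|u|^q,\qquad M(u)=\frac12(Du,u).
\]
Both are invariant under the group $\G$ of transformations
\[
gu(x)=e^{i\theta}\mu^nu\big(\delta_\mu(x_0^{-1}x)\big),\qquad
\theta\in\R,\ \mu>0,\ x_0\in\Hb^n,
\]
where $\delta_\mu(z,s)=(\mu z,\mu^2s)$. By a \emph{solution} of \eqref{NLS} on an interval $I$ we mean a
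distributional solution $u\in C(I;\dot H^1)$ along which $E$ and $M$ are constant.
For $n=1$, each datum in the Sobolev space $H^k(\Hb^1)$, $k>2$, generates such a solution locally in
time (see \cite{GL}).

A \emph{traveling wave} of speed $\beta$ is a nonzero solution of the form $u(z,s-\beta t)$. Its profile satisfies
\begin{equation}\label{TW}
(L-\beta D)u=|u|^{2/n}u,\qquad u\in\dot H^1\setminus\{0\},
\end{equation}
so it is a critical point of the action $S_\beta=E-\beta M$. Its \emph{Morse index} is the
maximal dimension of a real subspace on which $S_\beta''(u)$ is negative definite.
For $|\beta|<n$, we define
\begin{equation}\label{Q}
Q_\beta=(n^2-\beta^2)^{\frac n2}\,W^{-\frac{n+\beta}2}\,\cj W^{\,-\frac{n-\beta}2},
\qquad W=1+|z|^2-is,
\end{equation}
and $\Or_\beta=\{gQ_\beta;\ g\in\G\}$. All powers are principal values.
Our first two results are the following.

\begin{theorem}\label{th:ground}
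Let $n\geq1$ and $|\beta|<n$. Then $Q_\beta$ solves \eqref{TW}, and for any solution $u$ of \eqref{TW}
the following are equivalent:
\begin{itemize}
\item[(i)] $u$ has the least action among the solutions of \eqref{TW};
\item[(ii)] $u$ has Morse index one;
\item[(iii)] $u\in\Or_\beta$.
\end{itemize}
Moreover, with $\gamma_n=\pi^{n+1}/(4^nn!)$, every $u\in \dot H^1$ satisfies
\begin{equation}\label{GN}
((L-\beta D)u,u)\geq(n^2-\beta^2)\,\gamma_n^{\frac1{n+1}}\|u\|_{L^q}^2,
\end{equation}
with equality exactly for the multiples of elements of $\Or_\beta$.
\end{theorem}

\begin{theorem}\label{th:stab}
Let $\beta_*=n/\sqrt{2n+1}$, and let distances be measured in $\dot H^1$.
\begin{itemize}
\item[(i)] If $\beta_*<|\beta|<n$, there exist $\eps_0,C>0$ such that every solution of \eqref{NLS} on an interval
$I\ni0$ with $\dist(u(0),\Or_\beta)<\eps_0$ satisfies
\[
\sup_{t\in I}\dist(u(t),\Or_\beta)\leq C\dist(u(0),\Or_\beta).
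\]
\item[(ii)] If $|\beta|<\beta_*$, there exists $\eps_0>0$ such that no solution on $[0,\infty)$ with
$S_\beta(u(0))<S_\beta(Q_\beta)$ satisfies $\dist(u(t),\Or_\beta)<\eps_0$ for all $t\geq 0$.
There are such initial data in $C_c^\infty$ arbitrarily close to $Q_\beta$.
\end{itemize}
\end{theorem}

For the cubic equation on $\Hb^1$, the threshold is thus $1/\sqrt3$. When $\beta\to1$,
the waves concentrate on $\Ker(L-D)$, the space of CR functions. With $\Pi$ the
orthogonal projector onto this space, the limiting dynamics is, up to the sign of time,
\emph{the cubic Szeg\H{o} equation on $\Hb^1$} \cite{GG,Ga1}:
\begin{equation}\label{Szego}
i\partial_tu=\Pi(|u|^2u).
\end{equation}
The radial CR functions in $\dot H^1$ are the functions $u=F(w)$, $w=s+i|z|^2$, where $F$
belongs to the Hardy space $L^2_+(\R)$ of the upper half-plane $\C_+$. For these,
$M(u)=\frac\pi4\|F\|_{L^2(\R)}^2$. Here we can describe all traveling waves, and not only the ground states.

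\begin{theorem}\label{th:Szego}
Let $F\in L^2_+(\R)\setminus\{0\}$ and $c\in\R$. Then $F(w-ct)$ solves \eqref{Szego} if and only if $c>0$ and
\begin{equation}\label{Blaschke}
F^2=cB'
\end{equation}
for a finite Blaschke product $B$ of $\C_+$. In this case $F$ is rational. If it has $k$ zeros
in $\C_+$, then $B$ has degree $2k+1$ and $M=\frac{\pi^2}2c(2k+1)$.

For each $c>0$, every finite family of points of $\C_+$, with multiplicities, is the family of zeros of such a wave.
This family determines $B$ up to composition on the left with an automorphism of the unit disk.
\end{theorem}

These statements should be set beside the work of Gassot, who treated radial functions on $\Hb^1$.
In \cite{Ga1}, she constructed ground states for $|\beta|<1$ and proved their uniqueness for $\beta$ close to $1$.
She also identified the ground states of \eqref{Szego}, which form the case $k=0$ of Theorem \ref{th:Szego}.
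In \cite{Ga2}, she obtained a form of orbital stability for these waves, again near the speed $1$.
For $\beta=0$, the inequality \eqref{GN} is the theorem of Jerison and Lee \cite{JL}.
Theorems \ref{th:ground} and \ref{th:stab} remove the restrictions on speed, dimension, and symmetry,
and show that stability is lost at low speed.
Theorem \ref{th:Szego} differs markedly from the result of \cite{Po}. The waves are again rational,
but they form infinitely many families, of dimensions $2k+3$, and the ratio $M/c$ is quantized.

We prove Theorem \ref{th:ground} by transporting the problem to the unit sphere $S$ of $\C^N$, $N=n+1$,
endowed with its invariant probability measure $\sigma$. Let $\mathcal H_{j,k}$ be the space of
spherical harmonics of degree $j$ in $\xi$ and $k$ in $\bar\xi$, and let $v_{j,k}$ be the component of $v$ in this space.
For $a,b\geq0$ with $0<a+b<N$, we set
\[
\E[v]=\sum_{j,k\geq0}\lambda_{j,k}\|v_{j,k}\|_{L^2}^2,\qquad
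\lambda_{j,k}=\frac{(N-b)_j(N-a)_k}{(a)_j(b)_k}\in[1,+\infty],
\]
where $(a)_j=a(a+1)\cdots(a+j-1)$. Let $\X$ be the Hilbert space of those $v$ with $\E[v]<\infty$.
The following inequality is established in Section 2.

\begin{theorem}\label{th:HLS}
Let $N\geq2$, $a,b\geq0$, $0<a+b<N$, and $q=2N/(a+b)$. Then
\begin{equation}\label{Sob}
\|v\|_{L^q(S)}^2\leq\E[v]\qquad\text{for all } v\in\X .
\end{equation}
Equality holds if and only if $v=C(1-\xi\cdot\bar p)^{-a}(1-\bar\xi\cdot p)^{-b}$ with $C\in\C$ and $|p|<1$.
Equivalently to \eqref{Sob},
\[
\iint\frac{f(\eta)\cj{f(\xi)}\,d\sigma(\xi)d\sigma(\eta)}{(1-\xi\cdot\bar\eta)^{a}(1-\bar\xi\cdot\eta)^{b}}
\leq\kappa\|f\|_{L^{q'}}^2,\qquad
\kappa=\frac{\Gamma(N)\Gamma(N-a-b)}{\Gamma(N-a)\Gamma(N-b)} .
\]
\end{theorem}

The case $a=b$ is the sharp Hardy--Littlewood--Sobolev inequality of Frank and Lieb \cite{FL}.
We follow their scheme, which combines the center of mass normalization of Hersch \cite{Her} with the second variation.
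When $a\neq b$, the kernel is complex, the optimizers cannot be taken positive, and the real test functions of \cite{FL}
are no longer sharp. We use the multipliers $a\xi_l+b\bar\xi_l$ and $i(a\xi_l-b\bar\xi_l)$ instead.

The traveling waves correspond to $a+b=n$. The case $b=0$ concerns holomorphic functions,
and it has a consequence of independent interest. For $\alpha>m$, let $d\nu_\alpha$ be the probability measure
on the unit ball $\B^m\subset\C^m$ proportional to $(1-|z|^2)^{\alpha-m-1}dV$.

\begin{corollary}\label{cor:LS}
Let $m\geq 1$ and $m<a<\alpha$. Every holomorphic function $f\in L^2(\nu_a)$ satisfies
\[
\|f\|_{L^{2\alpha/a}(\nu_\alpha)}\leq\|f\|_{L^2(\nu_a)},
\]
with equality if and only if $f=C(1-z\cdot\bar p)^{-a}$, $|p|<1$.
\end{corollary}

For $m=1$, this was conjectured by Lieb and Solovej \cite{LS} and proved by Kulikov \cite{Ku}, by means of the
isoperimetric inequality in the hyperbolic plane. The case where $\alpha/a$ is an integer goes back to Burbea \cite{Bu}.
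We do not know of an earlier proof for $m\geq2$ and general exponents. Ours uses no isoperimetric inequality.

In Section 3, we diagonalize the linearized operator at $Q_\beta$. Theorems \ref{th:ground} and \ref{th:Szego}
are proved in Section 4. For the latter, we write $F$ as an eigenfunction of a Hankel operator and show that a
certain Wronskian is both holomorphic and real. This is reminiscent of the use of the Hopf differential in the
classification of half-harmonic maps \cite{MS}. In Section 5, we prove Theorem \ref{th:stab}
by adapting the methods of Weinstein \cite{We} and of Grillakis, Shatah, and Strauss \cite{GSS}.
The points that need care are the scaling invariance and the fact that $Q_\beta\notin L^2$ when $n=1$.

\begin{remark}\rm
The defocusing equation $i\partial_tu=Lu+|u|^{2/n}u$ has no traveling wave of speed $|\beta|\leq n$, by \eqref{Kohn}.
For every $|\beta|>n$ it has one, given by \eqref{Q} with $\beta^2-n^2$ in place of $n^2-\beta^2$.
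This follows from the identity \eqref{U} below.
\end{remark}

Several questions remain. Theorem \ref{th:stab} does not cover the speed $\beta_*$ itself.
It also makes no claim about the Cauchy problem: it applies to solutions as long as they exist, and
for $n\geq2$ we prove no existence result.
Finally, it would be interesting to decide whether the waves with $k\geq1$ in Theorem \ref{th:Szego}
are unstable, and whether they persist for \eqref{NLS} at speeds close to $1$.

\section{A Hardy--Littlewood--Sobolev-type theorem}

In this section $a,b,q,\kappa$ are as in Theorem \ref{th:HLS}, $n=N-1$, and $\delta=N-a-b$.
Complex conjugation exchanges the roles of $a$ and $b$, so we may assume $a>0$.
We write $\langle f,g\rangle=\int_Sf\bar g\,d\sigma$, and we denote by $K$ the operator with kernel
\[
K(\xi,\eta)=(1-\xi\cdot\bar\eta)^{-a}(1-\bar\xi\cdot\eta)^{-b}.
\]
Its eigenvalues are classical. We recall the computation.

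\begin{lemma}\label{lem:eigen}
On $\mathcal H_{j,k}$ we have $K=\kappa/\lambda_{j,k}$. Consequently,
\begin{equation}\label{dual}
\E[v]=\sup_{f\in L^2}\big(2\Re\langle v,f\rangle-\kappa^{-1}\langle Kf,f\rangle\big),
\end{equation}
and the two inequalities of Theorem \ref{th:HLS} are equivalent. The space $\X$ embeds continuously in $L^q$ and
compactly in $L^2$.
\end{lemma}

\begin{proof}
Let $Y$ be a harmonic polynomial of bidegree $(j,k)$. If $\eta$ is a standard Gaussian vector of $\C^N$,
a translation and the mean value property give
\[
\mathbb E\big[e^{z\cdot\bar\eta+\bar z\cdot\eta}Y(\eta)\big]=e^{|z|^2}Y(z).
\]
We compare the terms of equal bidegree in $z$ and use $\mathbb E|\eta|^{2d}=(N)_d$. Then
\[
\int_S\frac{(z\cdot\bar\eta)^{j+r}(\bar z\cdot\eta)^{k+r}}{(j+r)!\,(k+r)!}Y(\eta)\,d\sigma(\eta)
=\frac{|z|^{2r}Y(z)}{r!\,(N)_{j+k+r}},\qquad r\geq0,
\]
and the integrals corresponding to other pairs of exponents vanish. Hence, for $|z|<1$,
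\[
\int_SK(z,\eta)Y(\eta)\,d\sigma(\eta)=\frac{(a)_j(b)_k}{(N)_{j+k}}\,
{}_2F_1(a+j,b+k;N+j+k;|z|^2)\,Y(z).
\]
Letting $z$ tend radially to $S$, we obtain $\kappa/\lambda_{j,k}$ from Gauss's summation formula.
The limit is justified by $|1-r\zeta|\geq\frac12|1-\zeta|$ for $|\zeta|\leq1$, $0\le r\leq1$, and by $a+b<N$.
Formula \eqref{dual} and the equivalence follow by duality.

We have $|K(\xi,\eta)|=|1-\xi\cdot\bar\eta|^{-a-b}$ and $\sigma\{\eta;\ |1-\xi\cdot\bar\eta|<t\}\leq Ct^N$.
By the weak Young inequality \cite{FS}, $K$ maps $L^{q'}$ to $L^q$, and so $\X\subset L^q$.
The embedding in $L^2$ is compact because $\lambda_{j,k}\to\infty$ as $j+k\to\infty$.
\end{proof}

For $|p|<1$, let $\varphi_p$ be the involutive automorphism of the ball exchanging $0$ and $p$. We set
\[
k_p(\xi)=(1-|p|^2)^{\frac{a+b}2}K(\xi,p),\qquad T_pv=k_p\cdot(v\circ\varphi_p).
\]
We say that $v$ is \emph{balanced} if $\int\xi\,|v|^qd\sigma=0$.

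\begin{lemma}\label{lem:balance}
The map $T_p$ is an involution which preserves $\E$ and the $L^q$ norm. For each $v\in\X\setminus\{0\}$, there exists $p$
such that $T_pv$ is balanced.
\end{lemma}

\begin{proof}
By \cite[Chapters 2 and 3]{Ru},
\begin{equation}\label{Mobius}
1-\varphi_p(\xi)\cdot\cj{\varphi_p(\eta)}=\frac{(1-|p|^2)(1-\xi\cdot\bar\eta)}{(1-\xi\cdot\bar p)(1-p\cdot\bar\eta)},
\end{equation}
and the Jacobian of $\varphi_p$ on $S$ is $(1-|p|^2)^N|1-\xi\cdot\bar p|^{-2N}=|k_p|^q$.
Thus $T_p$ preserves the $L^q$ norm, $T_p^2=1$, and $K=T_pKT_p^*$. By \eqref{dual}, $T_p$ preserves $\E$.

Let $\|v\|_{L^q}=1$. We have $\int\xi|T_pv|^qd\sigma=\int\varphi_p(\xi)|v|^qd\sigma$. If $p\to p_0\in S$,
then $\varphi_p(\xi)\to p_0$ for all $\xi\neq p_0$, by \eqref{Mobius} with $\eta=0$. The integral is therefore a continuous
function of $p$ on the closed ball, equal to the identity on $S$. It has a zero by Brouwer's theorem.
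\end{proof}

The next identity is the heart of the matter.

\begin{lemma}\label{lem:mult}
For $v\in\X$ we have
\begin{equation}\label{mult}
\sum_{l=1}^N\E[\xi_lv]=\E[v]+\delta\sum_{j,k}\alpha_{j,k}\lambda_{j,k}\|v_{j,k}\|_{L^2}^2,
\end{equation}
where $\alpha_{j,0}=\frac1{a+j}$ and $\alpha_{j,k}=\frac{n-a}{(a+j)(n-a+k)}$ for $k\geq1$.
In particular,
\[
\sum_l\E[\xi_lv]\leq\Big(1+\frac\delta a\Big)\E[v],
\]
with equality only for constant $v$. If $b>0$, then also $\sum_l\E[\bar\xi_lv]\leq(1+\frac\delta b)\E[v]$.
\end{lemma}

\begin{proof}
It suffices to treat finite sums of harmonics. The left-hand side of \eqref{mult} is a $U(N)$-invariant Hermitian form,
and the $\mathcal H_{j,k}$ are irreducible and pairwise inequivalent \cite[Chapter 12]{Ru}.
So we may take $v\in\mathcal H_{j,k}$. On $S$ we have $\xi_lv=v_l^++v_l^-$, where
\[
v_l^-=\frac{\partial_{\bar\xi_l}v}{j+k+n}\in\mathcal H_{j,k-1},\qquad v_l^+\in\mathcal H_{j+1,k},
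\]
as one checks by applying the Laplacian to $\xi_lv-|\xi|^2v_l^-$. Euler's identity gives
\[
\sum_l\|v_l^-\|_{L^2}^2=\sum_l\langle v,\bar\xi_lv_l^-\rangle=\frac{k}{j+k+n}\|v\|_{L^2}^2,
\]
and therefore $\sum_l\|v_l^+\|_{L^2}^2=\frac{j+n}{j+k+n}\|v\|_{L^2}^2$. Moreover,
\[
\frac{\lambda_{j+1,k}}{\lambda_{j,k}}=1+\frac{\delta}{a+j},\qquad
\frac{\lambda_{j,k-1}}{\lambda_{j,k}}=1-\frac{\delta}{n-a+k}\quad(k\geq1).
\]
Formula \eqref{mult} follows from $(j+n)(n-a+k)-k(a+j)=(n-a)(j+k+n)$.
Since $n-a+k>0$ for $k\geq1$, we have $\alpha_{j,k}<1/a$ except when $j=k=0$.
The last assertion follows by conjugation.
\end{proof}

\begin{lemma}\label{lem:rigid}
Let $v\in\X\setminus\{0\}$. Assume that
\begin{equation}\label{second}
\E[\phi v]\geq\frac{\E[v]}{\|v\|_{L^q}^q}\int_S\big(|\phi|^2+(q-2)(\Re\phi)^2\big)|v|^qd\sigma
\end{equation}
for $\phi=a\xi_l+b\bar\xi_l$ and $\phi=i(a\xi_l-b\bar\xi_l)$, $1\leq l\leq N$. Then $v$ is constant.
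\end{lemma}

\begin{proof}
We add the $2N$ inequalities. The sum of the $|\phi|^2$ is $2(a^2+b^2)$, the sum of the $(\Re\phi)^2$ is $(a+b)^2$,
and $(q-2)(a+b)=2\delta$. By the parallelogram identity,
\[
a^2\sum_l\E[\xi_lv]+b^2\sum_l\E[\bar\xi_lv]\geq\big(a^2+b^2+\delta(a+b)\big)\E[v],
\]
the second sum being absent if $b=0$. Lemma \ref{lem:mult} gives the reverse inequality, and it is strict unless $v$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:HLS}]
Let $A>0$ be the infimum of $\E[v]$ under the constraint $\|v\|_{L^q}=1$. We first show that it is attained.
By Lemma \ref{lem:balance}, there is a balanced minimizing sequence $(v_i)$. We may assume that $v_i\to v$
weakly in $\X$ and almost everywhere, and that $|v_i|^qd\sigma$ converges weakly to a probability measure $\nu$.
Then $\int\xi\,d\nu=0$.

Suppose that $v=0$. Fix $e\in S$ and consider the $2N$ multipliers $\phi=\frac12(\xi_l\pm e_l)$, whose squared moduli add up to $1$.
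As $\alpha_{j,k}\to0$, the last term of \eqref{mult} tends to $0$ along $(v_i)$. Hence
\[
A\sum_\phi\|\phi v_i\|_{L^q}^2\leq\sum_\phi\E[\phi v_i]=\frac12\sum_l\E[\xi_lv_i]+\frac12\E[v_i]\longrightarrow A .
\]
Thus $\sum_\phi\|\phi\|_{L^q(\nu)}^2\leq1=\sum_\phi\|\phi\|_{L^2(\nu)}^2$. Since $q>2$, each $|\phi|$ is constant on the support of $\nu$.
So is $\Re(\xi_l\bar e_l)$, for every $l$ and $e$. Then $\nu$ is a Dirac mass on $S$, which contradicts $\int\xi\,d\nu=0$.

Therefore $t=\|v\|_{L^q}^q>0$. The Brezis--Lieb lemma \cite{BL} gives $\|v_i-v\|_{L^q}^q\to1-t$, so that
\[
A=\E[v]+\lim\E[v_i-v]\geq A\big(t^{2/q}+(1-t)^{2/q}\big).
\]
This forces $t=1$, and $v$ is a minimizer.

Now let $v$ be any minimizer. Replacing it by some $T_pv$, we assume that it is balanced. The multipliers $\phi$ of
Lemma \ref{lem:rigid} then satisfy $\int\phi|v|^qd\sigma=0$, and for small real $t$,
\[
\|(1+t\phi)v\|_{L^q}^2=1+t^2\int_S\big(|\phi|^2+(q-2)(\Re\phi)^2\big)|v|^qd\sigma+O(t^3).
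\]
The minimality of $v$ yields \eqref{second}, so $v$ is constant. Thus $A=1$, and the minimizers are multiples of $T_p1=k_p$.
Conversely, $k_p$ is a minimizer by Lemma \ref{lem:balance}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:LS}]
Write $\|f\|_a=\|f\|_{L^2(\nu_a)}$. The monomials are orthogonal, and $\|z^J\|_a^2=J!/(a)_{|J|}$.
Let $C(a,\alpha)\geq1$ be the supremum of $\int|f|^{2\alpha/a}d\nu_\alpha$ over $\|f\|_a=1$. For such $f$, the function
$P=|f|^2(1-|z|^2)^a$ is at most $1$, and
\[
\int|f|^{2\alpha/a}d\nu_\alpha=c_\alpha\int P^{\alpha/a}\frac{dV}{(1-|z|^2)^{m+1}},\qquad
c_\alpha=\frac{\Gamma(\alpha)}{m!\,\Gamma(\alpha-m)},
\]
with $V$ the normalized volume. Hence $C(a,\alpha)\leq C(a,\alpha')c_\alpha/c_{\alpha'}$ for $a\leq\alpha'\leq\alpha$.
Clearly $C(a,a)=1$. Also $C(a,N)=1$ for each integer $N>a$, by Theorem \ref{th:HLS} with $b=0$ applied to functions of the
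first $m$ variables, because the image of $\sigma$ on $\B^m$ is $\nu_N$. Taking $\alpha'=\max(a,\lfloor\alpha\rfloor)$, we get
\begin{equation}\label{limit}
C^*(\alpha):=\sup_{m<a<\alpha}C(a,\alpha)\longrightarrow1\qquad\text{as }\alpha\to\infty .
\end{equation}

We now prove that $C:=C(a,\alpha)\leq C':=C^*(\alpha+1)$. The maps $T_p$, with $b=0$, replace $P$ by $P\circ\varphi_p$ and so preserve
both norms. Along a maximizing sequence, $\sup P$ is bounded below, since $C\leq(\sup P)^{\alpha/a-1}c_\alpha/c_a+o(1)$.
We may thus assume that $|f(0)|$ is bounded below, and the Brezis--Lieb argument gives a maximizer $f$.
Set $r=2\alpha/a$. As in Lemma \ref{lem:balance}, we can arrange that $\int z|f|^rd\nu_\alpha=0$.
The second variations in the directions $z_lf$ and $iz_lf$ add up to
\[
\frac\alpha a\int|z|^2|f|^rd\nu_\alpha\leq C\sum_{l=1}^m\|z_lf\|_a^2=C\Big(1-\frac{a-m}a\,\vartheta\Big),
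\qquad\vartheta=\|f\|_{a+1}^2\leq1 .
\]
The equality here is checked on monomials. Next, $(1-|z|^2)d\nu_\alpha=\frac{\alpha-m}\alpha d\nu_{\alpha+1}$, and H\"older's inequality gives
\[
\int|f|^rd\nu_{\alpha+1}\leq
\Big(\int|f|^{\frac{2(\alpha+1)}a}d\nu_{\alpha+1}\Big)^{\frac{\alpha-a}{\alpha+1}}
\Big(\int|f|^{\frac{2(\alpha+1)}{a+1}}d\nu_{\alpha+1}\Big)^{\frac{a+1}{\alpha+1}}\leq C'\vartheta .
\]
Combining these facts, we obtain
\begin{equation}\label{step}
(\alpha-a)C\leq\vartheta\big((\alpha-m)C'-(a-m)C\big).
\end{equation}
The last factor is positive and $\vartheta\leq1$, so $C\leq C'$. Thus $C^*(\alpha)\leq C^*(\alpha+1)$, and \eqref{limit} gives
$C^*\equiv1$. For a normalized and balanced maximizer, \eqref{step} now reads $\vartheta\geq1$, which means that $f$ is constant.
The equality cases follow by applying $T_p$.
\end{proof}

\section{Spectral properties of the linearized operator at $Q_\beta$}

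From now on,
\[
a=\frac{n+\beta}2,\qquad b=\frac{n-\beta}2,\qquad U=W^{-a}\cj W^{\,-b},
\]
so that $4ab=n^2-\beta^2$ and the two definitions of $q$ agree. We have $\bar Z_jW=0$ and $Z_jW=2\bar z_j$. Hence
\[
\sum_jZ_j\bar Z_jU=\Big(\frac{4ab|z|^2}{|W|^2}-\frac{2bn}{\cj W}\Big)U,\qquad
\sum_j\bar Z_jZ_jU=\Big(\frac{4ab|z|^2}{|W|^2}-\frac{2an}{W}\Big)U .
\]
By \eqref{Kohn}, $L-\beta D=-\frac an\sum Z_j\bar Z_j-\frac bn\sum\bar Z_jZ_j$. Therefore, for every real $\beta$,
\begin{equation}\label{U}
(L-\beta D)U=4ab\,|W|^{-2}U=(n^2-\beta^2)|U|^{2/n}U .
\end{equation}
We fix $|\beta|<n$ and write $Q=Q_\beta$. By \eqref{U}, $Q$ solves \eqref{TW}.

The Cayley transform $\Cay(z,s)=\big(\frac{2z}W,\frac{2-W}W\big)$ maps $\Hb^n$ onto $S$ minus a point.
Its Jacobian is a multiple of $|W|^{-2N}$ (see \cite{FL}), and
\[
\int_{\Hb^n}(f\circ\Cay)\,|W|^{-2N}=\gamma_n\int_Sf\,d\sigma .
\]

\begin{lemma}\label{lem:Cayley}
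The map $v\mapsto u=Q\cdot(v\circ\Cay)$ is an isomorphism from $\X$ onto $\dot H^1$.
With $\Gamma_\beta=\gamma_n(n^2-\beta^2)^{n+1}$, we have
\[
((L-\beta D)u,u)=\Gamma_\beta\,\E[v],\qquad\int_{\Hb^n}|u|^q=\Gamma_\beta\int_S|v|^qd\sigma .
\]
This map sends $\{e^{i\theta}k_p;\ \theta\in\R,\ |p|<1\}$ onto $\Or_\beta$.
\end{lemma}

\begin{proof}
The second identity holds because $|U|^q=|W|^{-2N}$. Let $\rho(z,s)=|z|^2-is$.
Folland and Stein \cite[Theorem 6.2]{FS} proved that $\rho^{-a}\bar\rho^{\,-b}$ is a nonzero multiple of a
fundamental solution of $L-\beta D$. Thus $(L-\beta D)^{-1}$ is given on $L^{q'}$ by convolution with a multiple of this function.
A direct computation shows that
\[
1-\Cay(x)\cdot\cj{\Cay(y)}=\frac{2\rho(y^{-1}x)}{W(x)\cj{W(y)}},
\]
whence $(\rho^{-a}\bar\rho^{\,-b})(y^{-1}x)=2^{-n}U(x)K(\Cay x,\Cay y)\cj{U(y)}$. For $f\in L^{q'}(S)$, it follows that
\[
(L-\beta D)^{-1}\big(|W|^{-2}U\,f\circ\Cay\big)=C\,U\,(Kf)\circ\Cay .
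\]
Taking $f=1$ and using \eqref{U}, we find $C=(4ab\kappa)^{-1}$. This gives the first identity for $v=Kf/\kappa$,
since then $\E[v]=\langle f,v\rangle$. These $v$ are dense in $\X$. The corresponding $u$ fill $(L-\beta D)^{-1}L^{q'}(\Hb^n)$,
which is dense in $\dot H^1$.

For $p=(p',p_N)$, we compute
\[
W(x)\big(1-\Cay(x)\cdot\bar p\big)=(1+\bar p_N)\big(\rho(x_0^{-1}x)+\mu^{-2}\big),
\]
where
\[
x_0=\Big(\frac{p'}{1+p_N},\Im\frac{1-\bar p_N}{1+\bar p_N}\Big),\qquad\mu^{-2}=\frac{1-|p|^2}{|1+p_N|^2}.
\]
The map $p\mapsto(x_0,\mu)$ is a diffeomorphism from the ball onto $\Hb^n\times(0,\infty)$.
So $Q\cdot(k_p\circ\Cay)$ is a multiple of the corresponding $gQ$. The two functions have the same $L^q$ norm,
and hence the multiple has modulus one.
\end{proof}

Let $X_1,\dots,X_{2n+3}$ be the generators of the action of $\G$. They are multiplication by $i$, the dilation
$\Lambda=n+z\cdot\partial_z+\bar z\cdot\partial_{\bar z}+2s\partial_s$, the derivative $\partial_s$, and $2n$
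horizontal right-invariant vector fields. As $q>2$, the action $S_\beta$ is of class $C^2$ on $\dot H^1$.
We denote by $\Lin=S_\beta''(Q)$ the linearized operator. It is $\R$-linear and symmetric from $\dot H^1$ to $\dot H^{-1}$.

\begin{proposition}\label{prop:Hess}
The functions $X_jQ$ form a basis of $\Ker\Lin$. There is a closed subspace $\mathcal P$ such that
$\dot H^1=\R Q\oplus\Ker\Lin\oplus\mathcal P$, this sum is orthogonal for the form $(\Lin\cdot,\cdot)$,
and the form is negative on $\R Q$ and coercive on $\mathcal P$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:Cayley}, we have to study
\[
h[v]=\E[v]-\|v\|_{L^2}^2-\frac2n\|\Re v\|_{L^2}^2,\qquad
\lambda_{j,k}=\Big(1+\frac ja\Big)\Big(1+\frac kb\Big).
\]
This form splits along the spaces $\mathcal H_{j,k}+\mathcal H_{k,j}$. On constants it equals $-\frac2n(\Re v)^2$.
For $j\neq k$, put $x=v_{j,k}$ and $y=\cj{v_{k,j}}$. The contribution of the corresponding block is
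\begin{equation}\label{block}
(\lambda_{j,k}-1)\|x\|_{L^2}^2+(\lambda_{k,j}-1)\|y\|_{L^2}^2-\frac1n\|x+y\|_{L^2}^2 .
\end{equation}
For $(j,k)=(1,0)$, this equals $\frac1{abn}\|bx-ay\|_{L^2}^2$. It is nonnegative, and it vanishes exactly when
$v=a\,\xi\cdot\bar p+b\,\bar\xi\cdot p$ with $p\in\C^N$.

For $j+k\geq2$, we claim that
\[
\frac1{\lambda_{j,k}-1}+\frac1{\lambda_{k,j}-1}\leq\frac n2 .
\]
If $jk=0$, the left-hand side is $n/(j+k)$. Otherwise, both denominators are at least $\frac1a+\frac1b\geq\frac4n$.
By the Cauchy--Schwarz inequality, \eqref{block} is then at least half the sum of its first two terms.
Likewise, $h\geq\frac12(\lambda_{j,j}-1)\|v\|_{L^2}^2$ on $\mathcal H_{j,j}$ for $j\geq1$.
Thus $h\geq c\,\E$ on the sum of the blocks with $j+k\geq2$.

Finally, $k_p=1+a\,\xi\cdot\bar p+b\,\bar\xi\cdot p+O(|p|^2)$. So the kernel of $h$, which has dimension $2n+3$,
is the tangent space at $1$ to $\{e^{i\theta}k_p\}$. We conclude by Lemma \ref{lem:Cayley}.
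\end{proof}

We fix $\chi_1,\dots,\chi_{2n+3}\in C_c^\infty$ with $(X_jQ,\chi_k)=\delta_{jk}$, and we set
\[
\mathcal Y=\{\eps\in\dot H^1;\ (\eps,\chi_k)=0\text{ for all }k\}.
\]
This is a closed complement of $\Ker\Lin$.

\begin{corollary}\label{cor:coer}
If $(\Lin\Psi,\Psi)<0$, there exist $c,C>0$ such that
\[
(\Lin\eps,\eps)+C(\Lin\Psi,\eps)^2\geq c\|\eps\|^2\qquad\text{for all }\eps\in\mathcal Y .
\]
\end{corollary}

\begin{proof}
On $\dot H^1/\Ker\Lin$, the form is represented by an invertible operator and has index one. Its restriction to the
$\Lin$-orthogonal complement of $\Psi$ is therefore nonnegative and invertible, hence coercive.
Write $\eps=t\Psi+\eps'$ accordingly, with $t=(\Lin\Psi,\eps)/(\Lin\Psi,\Psi)$. Then
\[
(\Lin\eps,\eps)+2t^2|(\Lin\Psi,\Psi)|=t^2|(\Lin\Psi,\Psi)|+(\Lin\eps',\eps').
\]
The right-hand side controls the square of the quotient norm, which is equivalent to $\|\cdot\|$ on $\mathcal Y$.
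\end{proof}

The formula $Q_\beta=(n^2-\beta^2)^{n/2}|W|^{-n}e^{-i\beta\arg W}$ shows that $\beta\mapsto Q_\beta$ is smooth in $\dot H^1$.
Set $R=\partial_\beta Q_\beta$ and
\[
d(\beta)=S_\beta(Q_\beta)=\frac{\gamma_n}{2(n+1)}(n^2-\beta^2)^{n+1}.
\]
Differentiating \eqref{TW} and the relation $d'(\beta)=-M(Q_\beta)$, we get
\begin{equation}\label{slope}
\Lin R=DQ,\qquad(\Lin R,R)=-d''(\beta)=\gamma_n(n^2-\beta^2)^{n-1}\big(n^2-(2n+1)\beta^2\big).
\end{equation}

\section{Classification of traveling waves}

\begin{proof}[Proof of Theorem \ref{th:ground}]
The inequality \eqref{GN} and its equality cases follow from Theorem \ref{th:HLS} and Lemma \ref{lem:Cayley}.
Let $u=Q\cdot(v\circ\Cay)$ solve \eqref{TW}. Then $v$ is a critical point of $\frac12\E[v]-\frac1q\|v\|_{L^q}^q$, so that
\[
\E[v]=\|v\|_{L^q}^q,\qquad S_\beta(u)=d(\beta)\|v\|_{L^q}^q .
\]
By \eqref{Sob}, $\|v\|_{L^q}\geq1$, with equality if and only if $v=e^{i\theta}k_p$. Thus (i) and (iii) are equivalent.
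Proposition \ref{prop:Hess} shows that (iii) implies (ii).

Assume (ii). The maps $T_p$ preserve the action, so we may suppose that $v$ is balanced.
Let $h_v$ be the Hessian at $v$. The equation for $v$ gives
\[
h_v(v,f)=-(q-2)\Re\int_S|v|^{q-2}v\bar f\,d\sigma .
\]
In particular, $h_v(v,v)<0$. As the index is one, $h_v$ is nonnegative on the $h_v$-orthogonal complement of $v$.
This complement contains $\phi v$ for the multipliers $\phi$ of Lemma \ref{lem:rigid}, and the inequality
$h_v(\phi v,\phi v)\geq0$ is exactly \eqref{second}. So $v$ is constant, of modulus one, and (iii) holds.
\end{proof}

We turn to the Szeg\H{o} equation, with $n=1$. The function $u=F(w)$ is the profile of a traveling wave of speed $c$ if and only if
$cDu=\Pi(|u|^2u)$. Since $\Pi$ commutes with rotations in $z$, it suffices to test this equation against radial CR functions.
It then reads
\begin{equation}\label{weak}
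\frac c2\int_\R F\bar G\,dx=\int_{\C_+}|F|^2F\bar G\,dA\qquad\text{for all }G\in L^2_+(\R),
\end{equation}
where $dA$ is the area measure. The choice $G=F$ shows that $c>0$.

Let $\psi$ be a conformal map from the unit disk $\D$ onto $\C_+$, and let $f=\sqrt{\psi'}\,F\circ\psi$.
Then $f$ belongs to the Hardy space $L^2_+(\T)$, and \eqref{weak} keeps its form, with $\R$ and $\C_+$ replaced by $\T$ and $\D$.
Let $\Phi$ be the primitive of $f^2$ in $\D$ vanishing at $0$. By Hardy's inequality, its Taylor coefficients are summable,
so $\Phi$ is continuous on $\cj\D$. Testing against $\zeta^m$, we see that \eqref{weak} is equivalent to
\begin{equation}\label{Hankel}
cf_m=\sum_{l\geq0}\Phi_{m+l+1}\bar f_l\quad(m\geq0),\qquad\text{that is,}\qquad cf=\Pi_\T(\bar\zeta\Phi\bar f),
\end{equation}
where $\Pi_\T$ is the projector onto $L^2_+(\T)$.

\begin{lemma}\label{lem:reg}
If $f\in L^2_+(\T)$ solves \eqref{Hankel}, then $f$ belongs to the Sobolev space $H^1(\T)$.
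\end{lemma}

\begin{proof}
Write $\Phi=\Phi^{(1)}+\Phi^{(2)}$, where $\Phi^{(1)}$ is a polynomial and $\|\Phi^{(2)}\|_{L^\infty}$ is so small that
$Tg=c^{-1}\Pi_\T(\bar\zeta\Phi^{(2)}\bar g)$ is a strict contraction on both $L^2$ and $L^8$.
Then $f-Tf$ is a polynomial, so $f\in L^8$. Hence $\Phi'\in L^4(\T)$ and $\Phi\in C^{3/4}(\T)$.

By Jackson's theorem, $\Phi$ is within $Cm^{-3/4}$ of a trigonometric polynomial of degree at most $m$, uniformly on $\T$.
In \eqref{Hankel}, such a polynomial does not contribute to the $f_l$ with $l\geq m$. Therefore
$\sum_{l\geq m}|f_l|^2\leq Cm^{-3/2}$, and $(f_l)\in\ell^1$. Finally,
\[
cm|f_m|\leq\sum_l(m+l+1)|\Phi_{m+l+1}||f_l|,
\]
and the right-hand side is in $\ell^2$ by Young's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:Szego}]
Let $f\neq0$ solve \eqref{Hankel}. Define $h$ on $\T$ by
\[
\bar h=\Phi\bar f-c\zeta f .
\]
By \eqref{Hankel} and Lemma \ref{lem:reg}, $h\in L^2_+(\T)\cap H^1(\T)$.
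The Wronskian $\Theta=fh'-f'h$ therefore belongs to $L^2_+(\T)$.
On $\T$, where $\zeta=e^{i\theta}$, we have $\partial_\theta\Phi=i\zeta f^2$ and
\begin{align*}
-i\,\cj{\zeta\Theta}&=\bar f\partial_\theta\bar h-\bar h\partial_\theta\bar f
=\bar f^2\partial_\theta\Phi-c\big(\bar f\partial_\theta(\zeta f)-\zeta f\partial_\theta\bar f\big)\\
&=i\zeta\big(|f|^4-c|f|^2-2c\Im(\bar f\partial_\theta f)\big).
\end{align*}
Hence $\zeta^2\Theta$ is real on $\T$. It lies in $L^2_+(\T)$ and vanishes at the origin, so $\Theta=0$.
Thus $h=\bar\gamma f$ for some $\gamma\in\C$, and
\[
(\Phi-\gamma)\bar f=c\zeta f .
\]
Since $f\neq0$ almost everywhere on $\T$, the function $B=(\Phi-\gamma)/c$ has modulus one on $\T$.
It is holomorphic in $\D$ and continuous on $\cj\D$, so it is a finite Blaschke product, and $f^2=cB'$.

Conversely, assume that $f^2=cB'$, with $f\neq0$ holomorphic and $B$ a finite Blaschke product.
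On $\T$ we have $\zeta B'/B=|B'|>0$, and therefore
\begin{equation}\label{reflect}
B\bar f=\zeta f .
\end{equation}
As $\Phi=c(B-B(0))$, we get $\bar\zeta\Phi\bar f=cf-cB(0)\cj{\zeta f}$, which gives \eqref{Hankel}.
The relation $f^2=cB'$ is conformally invariant, so \eqref{Blaschke} is proved.

By \eqref{reflect}, $f$ extends by reflection to a meromorphic function on the Riemann sphere. Thus $f$ and $F$ are rational.
A Blaschke product of degree $m$ has exactly $m-1$ critical points in $\D$, counted with multiplicity.
Hence $m=2k+1$, and $\|F\|_{L^2(\R)}^2=c\int_\T|B'|=2\pi c(2k+1)$.

The last assertion follows from a theorem of Heins \cite{He}: any $m-1$ points of $\D$, with multiplicities, are the critical points of a
Blaschke product of degree $m$, unique up to composition on the left with an automorphism of $\D$.
We apply it to the given points with their multiplicities doubled. Then $B'$ has a holomorphic square root in $\D$.
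\end{proof}

\section{Orbital stability of traveling waves}

We begin with the modulation of a function close to the orbit.

\begin{lemma}\label{lem:mod}
There exist $\eps_1,C>0$ such that each $u$ with $\dist(u,\Or_\beta)<\eps_1$ can be written as
\[
u=g(Q+\eps),\qquad g\in\G,\quad\eps\in\mathcal Y,\quad\|\eps\|\leq C\dist(u,\Or_\beta).
\]
If $u(t)$ is a solution of \eqref{NLS} which stays in this neighborhood, then $g(t)$ is of class $C^1$.
\end{lemma}

\begin{proof}
We apply the implicit function theorem to the equations $(g^{-1}u-Q,\chi_k)=0$ near $u=Q$, $g=1$.
These are smooth in $g$, because $g$ can be moved onto $\chi_k$, and their differential in $g$ is invertible by the choice of the $\chi_k$.
The result extends to a neighborhood of $\Or_\beta$ by invariance. The local choices agree: the map $g\mapsto gQ$ is injective,
and $gQ\rightharpoonup0$ as $g\to\infty$, so that $g$ is close to $1$ whenever $gQ$ is close to $Q$.
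For a solution, $\partial_tu\in C(I;\dot H^{-1})$, and the equations are of class $C^1$ in $(t,g)$.
\end{proof}

In the notation of this lemma, we have
\begin{equation}\label{Taylor}
\begin{split}
S_\beta(u)-d(\beta)&=\tfrac12(\Lin\eps,\eps)+o(\|\eps\|^2),\\
M(u)-M(Q)&=(DQ,\eps)+O(\|\eps\|^2).
\end{split}
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:stab} \textup{(i)}]
By \eqref{slope}, $(\Lin R,R)<0$ and $\Lin R=DQ$. Corollary \ref{cor:coer} with $\Psi=R$ and \eqref{Taylor} show that,
for a suitable constant $C_1$, the functional
\[
\mathcal F(u)=S_\beta(u)-d(\beta)+C_1\big(M(u)-M(Q)\big)^2
\]
is comparable to $\dist(u,\Or_\beta)^2$ in a fixed tubular neighborhood of $\Or_\beta$.
It is conserved, and the conclusion follows by continuity in time.
\end{proof}

For the instability, we need a negative direction which is symplectically orthogonal to the orbit.
We also need it to be localized, since it will be paired in $L^2$ with functions of $\dot H^1$.

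\begin{lemma}\label{lem:Psi}
If $|\beta|<\beta_*$, there exists $\Psi\in C_c^\infty$ such that $(\Lin\Psi,\Psi)<0$ and $(iX_jQ,\Psi)=0$ for all $j$.
\end{lemma}

\begin{proof}
Let $\mathcal D$ be the space of functions in $C_c^\infty$ which are even in $z$. For the $2n$ horizontal fields, $X_jQ$ is odd in $z$.
So only three conditions remain on $\mathcal D$: the vanishing of $\ell_k=(ik,\cdot)$ for $k=iQ,\ \Lambda Q,\ \partial_sQ$.
Let $\mathcal D_0\subset\mathcal D$ be the subspace they define.

By \eqref{slope}, $(\Lin R,R)>0$. The even function
\[
\Psi_0=Q-\frac{(\Lin R,Q)}{(\Lin R,R)}R
\]
satisfies $(\Lin\Psi_0,\Psi_0)\leq(\Lin Q,Q)<0$ and $\ell_{\partial_sQ}(\Psi_0)=-(\Lin R,\Psi_0)=0$.
It suffices to show that $\Psi_0$ lies in the closure of $\mathcal D_0$ in $\dot H^1$, modulo $\Ker\Lin$.

Assume first that $n=1$. By the Hahn--Banach theorem, the closure of $\mathcal D_0$ consists of the even functions annihilated by
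those $\ell_k$ which are continuous on $\dot H^1$, where $k=\alpha_1iQ+\alpha_2\Lambda Q+\alpha_3\partial_sQ$.
Such a $k$ belongs to $\dot H^1\cap\dot H^{-1}\subset L^2$. On the other hand,
\[
k=(i\alpha_1-\alpha_2)Q+O(|W|^{-2}),
\]
with $|W|^{-2}\in L^2$ and $Q\notin L^2$. So $\alpha_1=\alpha_2=0$, and $\Psi_0$ lies in the closure.

Assume now that $n\geq2$. Then $Q$, $\Lambda Q$, and $R$ belong to $H^1=\dot H^1\cap L^2$, where the three functionals are continuous.
We have $(\Lambda Q,Q)=-\|Q\|_{L^2}^2\neq0$, so the form $(i\cdot,\cdot)$ is nondegenerate on the span of $iQ$ and $\Lambda Q$.
By adding an element of this span to $\Psi_0$, we can make $\ell_{iQ}$ and $\ell_{\Lambda Q}$ vanish.
This does not affect $\ell_{\partial_sQ}$, which is zero on $\Ker\Lin$.
The resulting function lies in the closure of $\mathcal D_0$ in $H^1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:stab} \textup{(ii)}]
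Since $(\Lin Q,Q)<0$, we have $S_\beta((1+\eta)Q)<d(\beta)$ for small $\eta\neq0$. By density, this gives the required data.

Suppose that $u$ is a solution on $[0,\infty)$ with $S_\beta(u)=d(\beta)-\eta$ for some $\eta>0$, and that it stays within $\eps_0$ of $\Or_\beta$.
Here $\eps_0$ is small and independent of $u$. Write $u=g(Q+\eps)$ as in Lemma \ref{lem:mod}.
Let $\mu(t)$ be the dilation parameter of $g(t)$, and put $\tau=\int_0^t\mu^2dt$.
We have $E'=S_\beta'+\beta D$, and $-i\beta D=-\beta\partial_s$ is one of the generators. Hence, in the sense of distributions,
\begin{equation}\label{modeq}
\partial_\tau\eps=-iS_\beta'(Q+\eps)-\sum_jm_jX_j(Q+\eps),
\end{equation}
where the $m_j$ are real and the coefficient of $\Lambda$ is $\partial_\tau\log\mu$.
Testing \eqref{modeq} against the $\chi_k$ gives $|m_j|\leq C\|\eps\|$.
In particular, $|\partial_t\mu^{-2}|=2|\partial_\tau\log\mu|\leq C$, and so $\tau\to\infty$ as $t\to\infty$.

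Let $\Psi$ be given by Lemma \ref{lem:Psi}, and set $\mathcal A=(i\eps,\Psi)$. This quantity is bounded.
By \eqref{modeq} and the conditions $(iX_jQ,\Psi)=0$,
\[
\partial_\tau\mathcal A=(S_\beta'(Q+\eps),\Psi)-\sum_jm_j(iX_j\eps,\Psi)=(\Lin\Psi,\eps)+o(\|\eps\|).
\]
By \eqref{Taylor}, we have $\|\eps\|^2\geq c\eta$ and $(\Lin\eps,\eps)\leq o(\|\eps\|^2)$.
If $\eps_0$ is small enough, Corollary \ref{cor:coer} then gives $|(\Lin\Psi,\eps)|\geq c\|\eps\|$.
Therefore $|\partial_\tau\mathcal A|\geq c\sqrt\eta$ for all $\tau\geq0$.
Being continuous, $\partial_\tau\mathcal A$ has a constant sign. Thus $\mathcal A$ is unbounded, which is a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGX} H. Bahouri, P. G\'erard, C.-J. Xu,
\emph{Espaces de Besov et estimations de Strichartz g\'en\'eralis\'ees sur le groupe de Heisenberg},
J. Anal. Math. 82 (2000), 93--118.

\bibitem{BL} H. Brezis, E. H. Lieb,
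\emph{A relation between pointwise convergence of functions and convergence of functionals},
Proc. Amer. Math. Soc. 88 (1983), 486--490.

\bibitem{Bu} J. Burbea,
\emph{Sharp inequalities for holomorphic functions},
Illinois J. Math. 31 (1987), 248--264.

\bibitem{FS} G. B. Folland, E. M. Stein,
\emph{Estimates for the $\bar\partial_b$ complex and analysis on the Heisenberg group},
Comm. Pure Appl. Math. 27 (1974), 429--522.

\bibitem{FL} R. L. Frank, E. H. Lieb,
\emph{Sharp constants in several inequalities on the Heisenberg group},
Ann. of Math. 176 (2012), 349--381.

\bibitem{Ga1} L. Gassot,
\emph{On the radially symmetric traveling waves for the Schr\"odinger equation on the Heisenberg group},
arXiv:1904.07010.

\bibitem{Ga2} L. Gassot,
\emph{On the orbital stability of a family of traveling waves for the cubic Schr\"odinger equation on the Heisenberg group},
arXiv:1909.07071.

\bibitem{GL} L. Gassot, M. Latocca,
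\emph{Probabilistic local well-posedness for the Schr\"odinger equation posed for the Grushin Laplacian},
arXiv:2103.03560.

\bibitem{GG} P. G\'erard, S. Grellier,
\emph{The cubic Szeg\H{o} equation},
Ann. Sci. \'Ec. Norm. Sup\'er. 43 (2010), 761--810.

\bibitem{GG26} P. G\'erard, S. Grellier,
\emph{Soliton and breather resolution for the cubic Szeg\H{o} flow on the line},
arXiv:2606.20775.

\bibitem{GSS} M. Grillakis, J. Shatah, W. Strauss,
\emph{Stability theory of solitary waves in the presence of symmetry, I},
J. Funct. Anal. 74 (1987), 160--197.

\bibitem{He} M. Heins,
\emph{On a class of conformal metrics},
Nagoya Math. J. 21 (1962), 1--60.

\bibitem{Her} J. Hersch,
\emph{Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes},
C. R. Acad. Sci. Paris S\'er. A 270 (1970), 1645--1648.

\bibitem{JL} D. Jerison, J. M. Lee,
\emph{Extremals for the Sobolev inequality on the Heisenberg group and the CR Yamabe problem},
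J. Amer. Math. Soc. 1 (1988), 1--13.

\bibitem{Ku} A. Kulikov,
\emph{Functionals with extrema at reproducing kernels},
Geom. Funct. Anal. 32 (2022), 938--949.

\bibitem{LS} E. H. Lieb, J. P. Solovej,
\emph{Wehrl-type coherent state entropy inequalities for $SU(1,1)$ and its $AX+B$ subgroup},
in: Partial Differential Equations, Spectral Theory, and Mathematical Physics, EMS Press, 2021, 301--314.

\bibitem{MS} V. Millot, Y. Sire,
\emph{On a fractional Ginzburg--Landau equation and $1/2$-harmonic maps into spheres},
Arch. Ration. Mech. Anal. 215 (2015), 125--210.

\bibitem{Po} O. Pocovnicu,
\emph{Traveling waves for the cubic Szeg\H{o} equation on the real line},
Anal. PDE 4 (2011), 379--404.

\bibitem{Ru} W. Rudin,
\emph{Function Theory in the Unit Ball of $\C^n$},
Springer, 1980.

\bibitem{We} M. I. Weinstein,
\emph{Lyapunov stability of ground states of nonlinear dispersive evolution equations},
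Comm. Pure Appl. Math. 39 (1986), 51--67.

\end{thebibliography}

\end{document}
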